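\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\hm}{\mathscr H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fS}{\mathfrak S}
\newcommand{\sV}{\mathsf V}
\newcommand{\eps}{\varepsilon}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\en}{\operatorname{en}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\diam}{\operatorname{diam}}
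\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Four-manifolds without Ahlfors regular contractible metrics]{Four-manifolds without Ahlfors regular, linearly locally contractible metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Freedman's $E_8$-manifold, and infinitely many other closed simply connected topological $4$-manifolds, carry no metric which is Ahlfors $4$-regular and linearly locally contractible. This answers a question of Heinonen and Semmes. In every other dimension, all closed manifolds carry such metrics. Linear local contractibility prevents cancellation in a weak limit of polyhedral fundamental cycles, and we use the resulting integral current to develop Yang-Mills theory without charts. Instantons of fractional charge, which have no counterpart on smooth or quasiconformal manifolds, are excluded by a perturbation of the anti-self-duality equation.
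\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Much of first order analysis can be carried out on a manifold equipped only with a distance, provided its balls have the right volume and can be contracted at their own scale. We show in this article that, in dimension four, these two conditions restrict the topology of the manifold. Manifolds are assumed connected, and metrics are assumed to induce the given topology.

\begin{defn}\label{def:main}
A compact metric space $X$ is Ahlfors $n$-regular if there is $C\geq 1$ with $C^{-1}r^n\leq\hm^n(B(x,r))\leq Cr^n$ for all $x\in X$ and $0<r\leq\diam X$. It is linearly locally contractible if there are $\lambda\geq1$ and $r_*>0$ such that every ball $B(x,r)$ with $r<r_*$ is contractible in $B(x,\lambda r)$.
\end{defn}

Semmes \cite{Se1} proved Poincar\'e inequalities on $n$-manifolds with these two properties. A $2$-sphere with these properties is quasisymmetric to the round sphere \cite{BK}, but in higher dimensions there need not be any quasisymmetric atlas \cite{Se2}. Every closed Lipschitz manifold carries a metric with both properties. By Sullivan's theorem \cite{Su}, so does every closed topological manifold of dimension $n\neq4$. Whether this remains true for $n=4$ is a question which goes back to the problem list of Heinonen-Semmes \cite{HS}. The closest earlier result is that of Donaldson-Sullivan \cite{DS}, who showed that some $4$-manifolds have no Lipschitz or quasiconformal atlas. Their analysis takes place in charts and so does not apply to the metrics of Definition~\ref{def:main}.

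Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be a closed oriented topological $4$-manifold with $H_1(X;\Z)=0$ and negative definite intersection form. Suppose that some $\mathsf e\in H^2(X;\Z)$ with $\mathsf e^2=-2$ is not the sum of two classes of square $-1$. Then no metric on $X$ is both Ahlfors $4$-regular and linearly locally contractible.
\end{thm}

Freedman \cite{Fr} realized every unimodular form by a closed simply connected $4$-manifold. The form $-E_8$ is even and represents $-2$, so we obtain a negative answer to the question.

\begin{cor}\label{cor:E8}
For every $k\geq1$, the connected sum of $k$ copies of the $E_8$-manifold has no Ahlfors $4$-regular, linearly locally contractible metric.
\end{cor}

For even $k$ these manifolds have vanishing Kirby-Siebenmann invariant. We do not decide whether the theorem extends to all non-diagonalizable definite forms.

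Our starting point is the idea of Sormani-Wenger \cite{SW}, which builds on work of Gromov \cite{Gr} and Greene-Petersen \cite{GP}. Linear local contractibility allows one to map the nerve of a Nagata covering back into the space with linear control. The fundamental class is therefore visible in every ball, and it cannot cancel in a weak limit of integral currents. We apply this to the nerves of a single space $X$ at all scales and obtain an integral current whose mass is comparable to $\hm^4$. Such currents were constructed differently by Basso-Marti-Wenger \cite{BMW}, and without a reference smooth or Lipschitz structure by Cavallucci-Marti-Mondino-Perales \cite{CMMP}. We need the approximating polyhedral cycles as well. The same idea yields a homotopy formula for differential forms, which extends Semmes' representation of functions in \cite{Se1} and makes it possible to study anti-self-dual connections on $X$. We then follow Fintushel-Stern \cite{FS}: the class $\mathsf e$ determines a one-dimensional moduli space with exactly one boundary point, which is absurd if the moduli space is compact.

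Compactness is the main difficulty, as the following example indicates.

\begin{example}\label{ex:cone}{\rm
Attach to the $-E_8$ plumbing the cone over its boundary, the Poincar\'e homology sphere. With a piecewise flat metric this polyhedron is Ahlfors $4$-regular and linearly locally contractible. It is a simply connected homology manifold with intersection form $-E_8$. Thus Theorem~\ref{thm:main} fails if a single non-manifold point is allowed.}
\end{example}

Our hypotheses give no quantitative control on the fundamental groups of annuli. An annulus may carry a nontrivial flat connection, and a fraction of an instanton may then concentrate inside it. Since $X$ is a manifold, a connection enclosing a fractional charge must have some energy in every sufficiently long annulus, but there is no uniform lower bound for this energy. We therefore modify the equation on finitely many annuli. The modification damps an almost flat connection by an arbitrarily small prescribed factor, so that too little energy remains further inside. The principle that discreteness of Chern-Simons values forces flat connections to exist appears, for smooth manifolds, in the work of Taubes \cite{Ta} and Daemi \cite{Da}. There one inserts periodic or cylindrical ends, which are not available in our setting.

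Here is a plan of the article. Section~\ref{sec:prelim} introduces the nerves. In Section~\ref{sec:forms} we construct the current and prove the linear estimates, and in Section~\ref{sec:index} we compute the index. As in the work of Teleman \cite{Te} and in \cite{DS}, we use a measurable Hodge star; our function spaces and the use of Gehring's lemma follow \cite{DS}. Section~\ref{sec:small} contains a version of Uhlenbeck's gauge fixing theorem \cite{Uh}. The modified equation is prepared in Section~\ref{sec:model} and studied in Section~\ref{sec:damping}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
From now on $X$ is a closed oriented topological $4$-manifold with a metric as in Definition~\ref{def:main}. Unless stated otherwise, $C$ and $c$ denote positive constants depending only on $X$. All radii are below a threshold depending on $X$. In particular, every ball we use lies in an open set homeomorphic to $\R^4$. For $B=B(x,r)$ we write $\Lambda B=B(x,\Lambda r)$.

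Linear local contractibility gives the following by induction over skeleta.

\begin{lem}\label{lem:extend}
Let $\Sigma$ be a simplicial complex of dimension at most $5$. A map from its vertices to $X$ which sends adjacent vertices to points at distance at most $s$ has a continuous extension under which the image of each simplex has diameter at most $Cs$.
\end{lem}

\subsection{Nagata coverings and their nerves}
Put $r_j=2^{-j}$. The Nagata dimension of a metric space is at most its Assouad dimension \cite{LR}, which for $X$ is $4$. Thus $X$ is covered by nonempty sets $Y_v$, $v\in V_j$, of diameter at most $Cr_j$, such that no set of diameter at most $6r_j$ meets more than five of them. Since $X$ is doubling, a ball of radius $Mr_j$ meets at most $C(M)$ of them. Let $\cU_v$ be the open $3r_j$-neighborhood of $Y_v$. The nerve $\Sigma_j$ of these sets has dimension at most $4$.

As $X$ is connected, we can choose $cr_j$-separated points $x_v$ with $d(x_v,Y_v)\leq r_j$. Normalizing the functions
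\[
(2r_j-d(\cdot,Y_v))_+\,\min\{1,\ d(\cdot,\{x_w:w\neq v\})/cr_j\},
\]
we obtain a partition of unity $(\varphi_v)$ such that $\varphi_v$ is $C/r_j$-Lipschitz, $\varphi_v(x_v)=1$, and $B(y,r_j)\subset\cU_v$ whenever $\varphi_v(y)>0$. It defines a map $\varphi_j:X\to\Sigma_j$. We write $z_j$ for the simplicial $4$-cycle representing $\varphi_{j*}[X]$.

For a finite interval $J$ of integers and $v=(v_j)\in\prod_{j\in J}V_j$, put $\cU_v=\bigcap\cU_{v_j}$ and $\varphi_v=\prod\varphi_{v_j}$. We obtain a nerve $\Sigma_J$ and a map $\varphi_J:X\to\Sigma_J$. For $J\subset J'$ the projection $\pi:\Sigma_{J'}\to\Sigma_J$ is simplicial and $\pi\varphi_{J'}=\varphi_J$. Given a ball $B$, let $\Sigma_J^B$ be the full subcomplex on the vertices with $\cU_v\not\subset B$. Let $C^*_J(B)$ and $H^*_J(B)$ be the cochains and the cohomology of the pair $(\Sigma_J,\Sigma_J^B)$, with integer or real coefficients. For a $4$-cocycle $c$ we abbreviate $\langle c,\varphi_{J*}[X]\rangle$ to $\langle c,[X]\rangle$.

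\begin{lem}\label{lem:acyclic}
For every $M$ there is $M'\geq M$ such that the following holds for all large $j$. Let $J\subset[j,j+M]$, $J'=[j,j+M']$, $B=B(x,Mr_j)$ and $B'=B(x,M'r_j)$. Then $\pi^*:H^k_J(B)\to H^k_{J'}(B')$ vanishes for $k\leq3$. For $k=4$ it has the form $c\mapsto\langle c,[X]\rangle c_0$ for some class $c_0$.
\end{lem}

\begin{proof}
Use Lemma~\ref{lem:extend} to map the $5$-skeleton of $\Sigma_{J'}$ to $X$ by a map $g$ with $g(v)\in\cU_v$. Let $\sigma$ be a simplex and $y$ a common point of its sets $\cU_v$. If $M'$ is large then $g(\sigma)\subset B(y,r_{j+M})$. Hence $\varphi_Jg(\sigma)$ and $\pi(\sigma)$ both lie in the simplex $\{u:y\in\cU_u\}$ of $\Sigma_J$. If $\sigma\subset\Sigma^{B'}_{J'}$ and $M'$ is large, then this simplex lies in $\Sigma_J^B$ and $g(\sigma)$ misses $\lambda B$. So $\pi$ and $\varphi_Jg$ are homotopic as maps of pairs, and for $k\leq4$ the map $\pi^*$ factors through
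\[
\check H^k(X,X\setminus B)\to\check H^k(X,X\setminus\lambda B).
\]
By Poincar\'e duality this is the map $H_{4-k}(B)\to H_{4-k}(\lambda B)$, and the inclusion $B\subset\lambda B$ is null-homotopic.
\end{proof}

The relative cochain complexes in the lemma have bounded size. Thus, for given $M$, only finitely many combinatorial situations occur. We will use this repeatedly.

\section{The fundamental current and a homotopy formula}\label{sec:forms}

\subsection{Absence of cancellation}
We use the metric integral currents of \cite{AK}.

\begin{prop}\label{prop:current}
The coefficients of the cycles $z_j$ are uniformly bounded, and within distance $Cr_j$ of any point of $X$ there is a simplex with nonzero coefficient. There is $T\in\mathbf I_4(X)$ with $\partial T=0$ and $c\hm^4\leq\|T\|\leq C\hm^4$, such that $f_\#T$ represents $f_*[X]$ for every Lipschitz map $f$ from $X$ to a compact polyhedron or a closed smooth manifold.
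\end{prop}

\begin{proof}
Let $n\neq0$ be the coefficient of $\sigma$ in $z_j$ and $1_\sigma$ the dual cochain. By Lemma~\ref{lem:acyclic}, the integral class $\pi^*1_\sigma$ is divisible by $n$. It has infinite order, since its value on $[X]$ is $n$. There are finitely many possibilities for this class and for the finitely generated group containing it, so $|n|\leq C$.

Let $g:\Sigma_j\to X$ extend $v\mapsto x_v$ as in Lemma~\ref{lem:extend}. Then $g\varphi_j$ is $Cr_j$-close to the identity, hence homotopic to it for large $j$. So $g_*z_j=[X]$, and $g$ maps the support of $z_j$ onto $X$. This proves the first sentence.

Embed $X$ isometrically in $l^\infty(X)$, and let $T_j$ be the image of $z_j$ under the piecewise linear map $v\mapsto x_v$. Then $\|T_j\|(B(x,r))\leq Cr^4$ for $r\geq r_j$, and all supports lie in one compact set. By the compactness and closure theorems \cite[Theorems 5.2 and 8.5]{AK}, a subsequence converges weakly to an integral cycle $T$ supported in $X$, and $\|T\|(B(x,r))\leq Cr^4$.

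A map $f$ as in the statement has a Lipschitz extension to a neighborhood of $X$, and $f_\#T_j$ represents $f_*[X]$ for large $j$. In a compact Lipschitz neighborhood retract of Euclidean space, homology classes of integral cycles are closed under weak convergence with bounded mass \cite{FF}. Hence $f_\#T$ represents $f_*[X]$. In particular $\varphi_{j\#}T=z_j$, because $\dim\Sigma_j\leq4$. Since $\varphi_j$ is $C/r_j$-Lipschitz, a simplex with nonzero coefficient near $x$ forces $\|T\|(B(x,Cr_j))\geq cr_j^4$. The two bounds on balls show that $\|T\|$ is comparable to $\hm^4$.
\end{proof}

By the structure theory of rectifiable currents and sets (\cite[Theorem 4.5]{AK} and \cite{Ki}), almost all of $X$ is a disjoint union of Borel sets $X_i$ with uniformly biLipschitz charts $X_i\to\R^4$, in which $T$ is integration with a constant positive integer multiplicity. A $k$-form on $X$ is a measurable map to $\bigwedge^k\R^4$. The charts give differentials of Lipschitz functions, a pointwise inner product, a Hodge star, and a splitting $\omega=\omega^++\omega^-$ of $2$-forms. We integrate in the charts, with multiplicity. The resulting measure is comparable to $\hm^4$.

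A Lipschitz form is a finite sum of forms $f_0\,df_1\wedge\dots\wedge df_k$ with Lipschitz $f_i$. These forms are dense in $L^s$ for $s<\infty$, and $\partial T=0$ is Stokes' theorem for them. We define $d$ on locally integrable forms weakly, by testing against Lipschitz forms. A cochain $c$ on $\Sigma_J$ has the Whitney form
\[
\cW c=\sum c(v_0,\dots,v_k)\,\varphi_{v_0}\,d\varphi_{v_1}\wedge\dots\wedge d\varphi_{v_k}.
\]
The map $\cW$ is a cochain map and $\cW\pi^*=\cW$. By Proposition~\ref{prop:current} and de Rham's theorem for polyhedra, $\int\cW c=\langle c,[X]\rangle$ for $4$-cocycles, and $\int\cW c\wedge\cW c=\langle c\cup c,[X]\rangle$ for $2$-cocycles.

\subsection{The homotopy formula}

\begin{thm}\label{thm:homotopy}
For large $j$ there are linear operators $S_j$ and $K_j$ on forms of degree at most $3$ such that
\begin{equation}\label{eq:homotopy}
\omega=S_j\omega+dK_j\omega+K_jd\omega
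\end{equation}
whenever $\deg\omega\leq2$ and $\omega,d\omega\in L^s$ for some $s>1$. Their values at $x$ depend only on the values of the form on $B(x,Cr_j)$. Moreover:
\begin{enumerate}
\item $S_j=\cW I$, where $I$ maps forms to cochains on $\Sigma_j$, commutes with $d$, and satisfies $|I\omega(v_0,\dots,v_k)|\leq Cr_j^{k-4}\int_{B(x_{v_0},Cr_j)}|\omega|$.
\item If $0\leq1/s-1/t<1/4$ then $K_j:L^s\to L^t$ is compact, with norm at most $C_{s,t}\,r_j^{1-4/s+4/t}$.
\end{enumerate}
\end{thm}

\begin{proof}
Consider the nerves of the families $(\cU_v)_{v\in V_j\sqcup V_{j+1}}$. The level of a simplex is the least level of its vertices. To each oriented $k$-simplex $\sigma$ of level $j$, with $k\leq3$, we assign a real cochain $c_\sigma\in C^{4-k}_J(B)$, where $J\subset[j,j+C]$ and $B$ is a ball of radius $Cr_j$ about a vertex of $\sigma$. We require $|c_\sigma|\leq C$ and, after pulling back to a common nerve,
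\[
\langle c_v,[X]\rangle=1,\qquad dc_\sigma=(-1)^kc_{\partial\sigma}.
\]
For a vertex take $1_{\sigma'}/n$, where $\sigma'$ is a nearby simplex with coefficient $n\neq0$ in $z_j$. For $k\geq1$ the cochain $c_{\partial\sigma}$ is a cocycle, and for $k=1$ it vanishes on $[X]$. By Lemma~\ref{lem:acyclic} the equation for $c_\sigma$ is solvable after increasing $C$. It is a linear system with one of finitely many matrices, so it has a bounded solution.

Put $I\omega(\sigma)=\int\omega\wedge\cW c_\sigma$. Then $I$ commutes with $d$ and satisfies the bound in (1). On $X\times[0,1]$ consider the partition of unity consisting of the $(1-t)\varphi_v$, $v\in V_j$, and the $t\varphi_v$, $v\in V_{j+1}$. Let $k_j\omega$ be the integral over $t$ of the corresponding Whitney form of $I\omega$. Then $k_j$ has finite rank,
\[
S_{j+1}-S_j=dk_j+k_jd,\qquad |k_j\omega|(x)\leq Cr_j^{-3}\int_{B(x,Cr_j)}|\omega|.
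\]
Thus $k_j:L^s\to L^t$ has norm at most $Cr_j^{1-4/s+4/t}$, and $K_j=\sum_{i\geq j}k_i$ satisfies (2).

It remains to see that $S_i\omega\to\omega$ weakly in $L^s$ for $1<s<\infty$. The $S_i$ are uniformly bounded on every $L^s$, so we may take $\omega$ Lipschitz. For functions the convergence is uniform. In higher degree let $\omega=f\,d\beta$. Then $S_i\omega-f\,dS_i\beta\to0$ uniformly, by locality. By induction $S_i\beta\to\beta$ weakly, so the bounded sequence $dS_i\beta=S_id\beta$ tends weakly to $d\beta$.
\end{proof}

The last paragraph and Mazur's lemma show that Lipschitz forms of degree at most $2$ are dense in the Sobolev spaces below. The usual product, chain and Stokes formulas follow. Using cutoffs, \eqref{eq:homotopy} can be applied locally. We write $S,K$ for $S_j,K_j$ with one fixed $j$.

\subsection{Linear estimates}
For a $k$-form on a ball $B$ of radius $r$ we use the scale invariant norm $\|\omega\|_{s,B}=r^{k-4/s}\|\omega\|_{L^s(B)}$. The constant $\Lambda\geq2$ below depends only on $X$ and will be enlarged finitely many times.

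\begin{lem}\label{lem:gehring}
There is $p\in(2,3)$ such that every closed $2$-form $\omega\in L^2(\Lambda B)$ satisfies
\[
\|\omega\|_{p,B}\leq C(\|\omega\|_{2,\Lambda B}+\|\omega^+\|_{p,\Lambda B}).
\]
\end{lem}

\begin{proof}
Let $B'$ be a ball of radius comparable to $r_j$, and $\chi$ a cutoff for $B'$ supported in $2B'$. By \eqref{eq:homotopy},
\[
\int\chi^2(|\omega^+|^2-|\omega^-|^2)=\int\chi^2\omega\wedge S_j\omega-\int d(\chi^2)\wedge\omega\wedge K_j\omega.
\]
Since $K_j$ maps $L^{7/4}$ to $L^{7/3}$, we obtain $\|\omega\|_{2,B'}\leq C\|\omega\|_{7/4,CB'}+C\|\omega^+\|_{2,CB'}$. Gehring's lemma for doubling measures \cite[Theorem 3.3]{ZG} states that such an inequality on all balls implies the asserted one for all $p>2$ sufficiently close to $2$.
\end{proof}

Fix this $p$ and put $q=2p$. Let $\cV^0$ be the space of functions with $u,du\in L^q$, let $\cV^1$ be the space of $1$-forms with $a\in L^q$ and $da\in L^p$, and let $\cV^2$ be the space of self-dual $2$-forms in $L^p$. The operator $K$ is compact from $L^p$ to $L^q$ and from $L^q$ to $C^0$. In particular $\cV^0$ embeds compactly in $C^0$.

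\begin{lem}\label{lem:P}
For each ball $B=B(x,r)$ there are compact operators $P_B:L^q(\Lambda B)\to C^0(B)$ on $1$-forms and $R_B:L^p(\Lambda B)\to L^q(B)$ on $2$-forms, with scale invariant norms at most $C$, such that $P_Ba(x)=0$ and
\[
a-dP_Ba=R_B\,da,\qquad P_B\,du=u-u(x)
\]
for $a$ of class $\cV^1$ and $u$ of class $\cV^0$.
\end{lem}

\begin{proof}
Choose $j$ with $r\leq r_j<2r$. All vertices whose $\varphi_v$ is nonzero somewhere on $B$ lie in the simplex $\{v:x\in\cU_v\}$. Fix a vertex $v_0$ of it. On this simplex $Ia=d(Ia(v_0,\cdot))+Ida(v_0,\cdot,\cdot)$. Let $P_Ba$ be $K_ja+\cW(Ia(v_0,\cdot))$ minus its value at $x$, and let $R_B\omega=K_j\omega+\cW(I\omega(v_0,\cdot,\cdot))$.
\end{proof}

From now on $X$ also satisfies the topological hypotheses of Theorem~\ref{thm:main}.

\begin{lem}\label{lem:Q}
Closed forms in $\cV^1$ are exact, and $\|da\|_p\leq C\|d^+a\|_p$ on $\cV^1$. The operator $d^+$ has a bounded right inverse $Q:\cV^2\to\cV^1$ which is compact as a map to $L^q$. The same $Q$ has these properties when $p$ and $q$ are both replaced by $2$.
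\end{lem}

\begin{proof}
Closed $1$-forms are locally exact by Lemma~\ref{lem:P}, and $H^1(X;\R)=0$. Stokes' theorem gives $\|da\|_2=\sqrt2\|d^+a\|_2$, so the estimate follows from Lemma~\ref{lem:gehring}.

If $\omega=da$ with $a,\omega\in L^2$, then $\omega=dK\omega+S\omega$, and $S\omega=dSa$ lies in a finite-dimensional space of differentials of Lipschitz forms. So $K$ plus an operator of finite rank provides a primitive of $\omega$. In particular the exact forms are closed in $L^2$. A self-dual form $\phi\in L^2$ orthogonal to them is closed. Then $\phi=dK\phi+\cW c$ for a cocycle $c$, and $\|\phi\|_2^2=\langle c\cup c,[X]\rangle\leq0$. Thus $\omega\mapsto\omega^+$ is an isomorphism from exact to self-dual $L^2$ forms. Its inverse is bounded on $L^p$ by Lemma~\ref{lem:gehring}. Compose this inverse with the primitive above.
\end{proof}

\section{An index formula}\label{sec:index}

We represent a Euclidean vector bundle $\sV$ as the image of a Lipschitz field $\Pi$ of orthogonal projections of $\R^N$, and put $\cV^k(\sV)=\Pi(\cV^k\otimes\R^N)$. A connection is an operator $d_A=\Pi d+\alpha$ with $\alpha\in\cV^1(\mathfrak{so}(\sV))$. Its curvature $F_A$ lies in $L^p$.

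\begin{prop}\label{prop:index}
The map $d_A:\cV^0(\sV)\to\cV^1(\sV)$ has finite-dimensional kernel and closed range, and the range has a closed complement $\cT$ which embeds compactly in $L^q$. The map $d_A^+:\cT\to\cV^2(\sV)$ is Fredholm of index $i(\sV)+\dim\ker d_A$, where $i(\sV)$ is additive and independent of $A$. One has $i(\R)=-1$, and $i(L)=-2c_1(L)^2-2$ for a complex line bundle $L$.
\end{prop}

\begin{proof}
\emph{Step 1: a parametrix.} Put $\mathcal R_A(u,\phi)=d_Au+\Pi Q\phi$ and $\mathcal S_Aa=(\Pi Ka,d_A^+a)$. Let $k$ be a bounded operator into $\cV^1$ which is compact into $L^q$. Then $Kk$ is compact into $\cV^0$, by \eqref{eq:homotopy}. If $d_A^+k$ is also compact, then $k$ is compact into $\cV^1$, by Lemma~\ref{lem:Q}.

The first remark shows that $\Pi Kd_A-1$ and $\Pi K\Pi Q$ are compact. So are $d_A^+d_A=F_A^+$ and $d_A^+\Pi Q-1$. Thus $\mathcal S_A\mathcal R_A-1$ is compact. The second remark applies to $k=\mathcal R_A\mathcal S_A-1$. Hence $\mathcal R_A$ is Fredholm. It depends continuously on $A$, and we put $i(\sV)=-\ind\mathcal R_A$. We may take $\cT$ to agree with the range of $\Pi Q$ up to finite dimensions, and the general assertions follow. Lemma~\ref{lem:Q} gives $i(\R)=-1$.

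\emph{Step 2: passage to $L^2$.} Take $d_A=\Pi d$. Step 1 also works with all exponents equal to $2$. The original spaces are dense in the new ones, so the indices of $\mathcal R_A$ and $\mathcal S_A$ can only increase. Their sum is zero in both cases, so they do not change. Let $h$ be the adjoint of $d_A$, viewed as a map to $L^2$ from its domain with the graph inner product. Then $hd_A-1$ is compact. So $(h,d_A^+)\mathcal R_A$ is triangular with unit diagonal modulo compact operators, and $(h,d_A^+)$ has index $i(\sV)$.

On $\mathcal H=L^2(\bigwedge^0\oplus\bigwedge^1\oplus\bigwedge^2_+)$ the operator $d\oplus d^+$ is closed and has square zero. Let $\cD$ be its sum with its adjoint. This operator is self-adjoint, has bounded commutators with Lipschitz functions, and is odd for the grading which is $+1$ on $1$-forms and $-1$ otherwise. The two graded parts of $\ker\Pi\cD\Pi$ are the kernel of $(h,d_A^+)$ and the orthogonal complement of its range. Thus $i(\sV)$ is the graded dimension of $\ker\Pi\cD\Pi$.

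Each component $\omega$ of an element of the domain of $\cD$ has $d\omega$ and $d{*\omega}$ in $L^2$. By \eqref{eq:homotopy},
\begin{equation}\label{eq:divcurl}
\Big|\int(\omega-S_j\omega)\wedge\beta\Big|\leq Cr_j(\|\omega\|_2+\|d\omega\|_2)(\|\beta\|_2+\|d\beta\|_2).
\end{equation}
Taking $\beta=*\omega$, we see that $\cD$ has compact resolvent.

\emph{Step 3: a density point.} Let $x$ be a density point of a chart domain, say $X_1$, whose image $0$ is a density point of the image of the chart. Let $f:X\to\R^4$ be a Lipschitz extension of the chart. Every point of $B(x,r)$ is within $o(r)$ of $X_1$. So $f$ is biLipschitz on $B(x,r)$ up to an additive error $o(r)$, and $|f(y)|\geq c\,d(x,y)$ near $x$. Lemma~\ref{lem:extend} gives a continuous map $g$ from the Euclidean $r$-ball to $B(x,Cr)$ with $|fg-\mathrm{id}|=o(r)$. Hence $f$ has local degree $\pm1$ at $x$.

Let $X^n$ be $X$ rescaled by $2^n$, and $f_n=2^nf$. We pull back by $f_n$ objects on $\R^4$ which are constant near infinity, and extend them constantly away from $x$. Pull back a compactly supported $4$-form of integral one. By Proposition~\ref{prop:current} the integral is the local degree of $f$, and as $n\to\infty$ it tends to the multiplicity of $T$ on $X_1$. Both numbers are therefore $1$.

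Quaternionic line bundles on $X$ are classified by $c_2$. So $\sV=L\oplus L^{-1}$ is represented by $\Pi_n=\Pi\circ f_n$, where $\Pi$ is now a smooth projection on $\R^4$, equal to a constant $\Pi_\infty$ outside the unit ball, which defines the bundle on $S^4$ with $c_2=-c_1(L)^2$. Choose a smooth function $\psi$ which vanishes on the unit ball and equals $1$ near infinity, and put
\[
H_n=\begin{pmatrix}\Pi_n\cD\Pi_n&\psi\circ f_n\\ \psi\circ f_n&-\Pi_\infty\cD\Pi_\infty\end{pmatrix}
\]
on $X^n$, with the grading reversed on the second summand. The graded dimension of $\ker H_n$ is $i(\sV)-4i(\R)$. Let $H$ be the corresponding operator on $\R^4$. We show that $\ker H$ has the same graded dimension. This is a relative index argument in the spirit of \cite{GL}, with varying Hilbert spaces as in \cite{KS}.

\emph{Step 4: convergence.} The map $f_n$ identifies forms on $X_1$ isometrically with forms on $f_n(X_1)$. The complements of these two sets have measure tending to zero in balls of fixed radius. We say that a bounded sequence $u_n$ on $X^n$ converges weakly to $u$ if its restrictions to $X_1$ do, and strongly if in addition $\|u_n\|\to\|u\|$. Suppose that $u_n\to u$ weakly and $H_nu_n$ is bounded. Testing against pull-backs of smooth forms shows that $H_nu_n\to Hu$ weakly. Hence the operators $(H_n\pm i)^{-1}$ preserve weak convergence. Being mutually adjoint, they preserve strong convergence, and so does $\chi(H_n)$ for every $\chi\in C_0(\R)$.

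We claim that such a sequence $u_n$ converges strongly if it is supported in balls of fixed radius about $x$. Let $\omega_n\to\omega$ be a component, and fix a dyadic scale $s$. The form $S_j\omega_n$ at scale $s$ in $X^n$ is a bounded combination of boundedly many forms $\varphi_0\,d\varphi_1\wedge\dots\wedge d\varphi_k$. Along a subsequence the coefficients converge, and each $\varphi_i$ is uniformly approximated by the pull-back of a fixed Lipschitz function on $\R^4$. Let $\omega'$ be the resulting form on $\R^4$. Replacing one factor at a time and integrating by parts, we find
\[
\int S_j\omega_n\wedge\beta_n\to\int\omega'\wedge\beta
\]
whenever $\beta_n\to\beta$ weakly with $d\beta_n$ bounded. Using pull-backs of smooth forms in \eqref{eq:divcurl}, and then density, we get $|\int(\omega-\omega')\wedge*\omega|\leq Cs$. Using $\beta_n=*\omega_n$, we then get $\limsup|\|\omega_n\|^2-\|\omega\|^2|\leq Cs$. This proves the claim.

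If $u$ is supported where $\psi\circ f_n=1$, then $\|H_nu\|\geq\|u\|$. By a cutoff, a unit eigenvector with eigenvalue in $[-\frac12,\frac12]$ has norm at most $C/R$ outside the $R$-ball, for large $R$. The same inequality and Rellich's lemma show that $H$ has discrete spectrum near $0$. Choose $\eps<\frac12$ so that $H$ has no nonzero spectrum in $[-\eps,\eps]$, and let $Z_n$ be the spectral subspace of $H_n$ for this interval. By the claim, orthonormal eigenbases of $Z_n$ converge strongly, along a subsequence, to an orthonormal system in $\ker H$. The system is complete, as one sees by applying $\chi(H_n)$ with $\chi(0)=1$ and $\chi$ supported in $[-\eps,\eps]$. So the traces of the grading converge. The trace on $Z_n$ equals that on $\ker H_n$.

Thus $i(\sV)-4i(\R)$ is determined by $H$. Steps 3 and 4 apply equally to the flat torus. There the Atiyah-Singer theorem says that the index of $d_A^*\oplus d_A^+$ on $\sV$ exceeds that on the trivial bundle of the same rank by $-2p_1(\sV)$, see \cite{AHS}. Here $-2p_1(\sV)=4c_2(\sV)$, so $2i(L)+4=-4c_1(L)^2$.
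\end{proof}

\section{Connections of small energy}\label{sec:small}

Let $L$ be the line bundle with $c_1(L)=\mathsf e$, and let $\fg=\R\oplus L$. We consider connections on the $SO(3)$-bundle $\fg$ and gauge transformations of class $\cV^0$. Proposition~\ref{prop:index} gives
\begin{equation}\label{eq:indexone}
i(\fg)=1.
\end{equation}

Over a coordinate ball we write $\fg$ as the bundle of skew endomorphisms of a quaternionic line bundle $E$. Connections lift to $E$, and gauge transformations lift up to one global sign. A \emph{frame} is a unit section $s$ of $\operatorname{Hom}(E_0,E)$, where $E_0$ is a fixed quaternionic line, and its potential is $s^{-1}\nabla s$. It is \emph{based at $x$} if $E_0=E_x$ and $s(x)=1$. For maps between quaternionic lines we put $\sgn k=k/|k|$, and $\im k$ denotes the skew part of an endomorphism.

We normalize the inner product so that the form $\Omega(A)=-\langle F_A\wedge F_A\rangle$, whose density is $|F_A|^2-2|F_A^+|^2$, is the Chern-Weil form of $c_2$. For a Lipschitz function $\chi:X\to[0,1]$ put $\cs(\chi,A)=\int\chi\,\Omega(A)$. If $A'=A+a$, then
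\begin{equation}\label{eq:transgression}
\cs(\chi,A')-\cs(\chi,A)=\int d\chi\wedge\langle a\wedge(F_A+F_{A'}-\tfrac13a\wedge a)\rangle.
\end{equation}
In particular $\int\Omega(A)$ is independent of $A$. Applying Proposition~\ref{prop:current} to a Lipschitz classifying map, we see that it is an integer for a quaternionic line bundle on $X$, and that it equals $-p_1/4=1/2$ for $\fg$. Thus
\begin{equation}\label{eq:energy}
\|F_A\|_2^2=\tfrac12+2\|F_A^+\|_2^2.
\end{equation}
Let $\chi$ be supported in a coordinate ball, and let $D$ be a neighborhood of the closure of $\{0<\chi<1\}$. By \eqref{eq:transgression}, the number $\cs(\chi,A)$ is defined for connections on $E|_D$. Modulo $\Z$ it depends only on the isomorphism class of the connection over $D$, since gluing by an isomorphism over $D$ expresses the difference as a difference of Chern numbers.

For a ball $B$ put
\[
\Delta(B)=\inf_s\|\nabla s\|_{q,B},\qquad\en(B)=\|F_A\|_{2,B}+\|F_A^+\|_{p,B},
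\]
where the infimum is over frames on $B$.

\begin{lem}\label{lem:patch}
For every $M$ there are $\delta_M,C_M>0$ with the following property. Let $Y\subset Y'$ be open sets with $\diam Y'\leq Mr$, such that loops in the $r$-neighborhood of $Y$ are null-homotopic in $Y'$. If $\Delta(B(y,r))<\delta\leq\delta_M$ for all $y\in Y'$, then there is a frame on $Y$ with $r^{1-4/q}\|\nabla s\|_q\leq C_M\delta$.
\end{lem}

\begin{proof}
Fix $c\ll c'\ll1/\Lambda$. Take a maximal $cr$-separated set $\{y_i\}$ in $Y'$ and frames $s_i$ on $B(y_i,r)$ as in the hypothesis. Let $R$ be the $2$-complex whose simplices are the subsets of diameter at most $c'r$. For each edge, Lemma~\ref{lem:P} shows that $s_i^{-1}s_k$ is within $C\delta$ of a unit constant $c_{ik}$ on $B(y_i,3c'r)$. The product of these constants around a triangle is $1+O(\delta)$.

Consider the graph formed by the vertices within $2cr$ of $Y$ and the edges of length at most $4cr$. Its edges can be replaced by arcs of diameter at most $Ccr$. So each of its loops gives a loop which contracts in $Y'$, and a fine subdivision of the contraction shows that it is null-homotopic in $R$. Multiply the $s_i$ by constants so that $c_{ik}=1$ on a spanning forest of the graph. As $R$ has bounded size, the fundamental cycles are contracted using boundedly many triangles. Hence $|c_{ik}-1|\leq C_M\delta$ on the whole graph. Now take $s=\sgn\sum\chi_is_i$, with a $C/r$-Lipschitz partition of unity subordinate to the balls $B(y_i,2cr)$.
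\end{proof}

\begin{prop}\label{prop:reg}
There is $\eps_*\in(0,1)$ such that, after enlarging $\Lambda$, the condition $\en(\Lambda B)\leq\eps_*$ implies
\[
\Delta(B)+\|F_A\|_{p,B}\leq C\en(\Lambda B).
\]
\end{prop}

\begin{proof}
Suppose that a frame $s$ on $\Lambda^2B$ has a potential $a$ of norm $\delta\leq1$. Since $da=F_A-a\wedge a$, Lemma~\ref{lem:gehring} gives $\|da\|_{p,\Lambda B}\leq C(\en(\Lambda^2B)+\delta^2)$. With $u=P_Ba$, the frame $s\exp(-u)$ has potential $a-du+O(|u|(|a|+|du|))$. Hence $\Delta(B)\leq C(\en(\Lambda^2B)+\delta^2)$. Combining this with Lemma~\ref{lem:patch} and linear local contractibility, we obtain
\[
\Delta(B(y,r))\leq C_1\en(B(y,C_1r))+C_1\sup_{d(y,y')\leq C_1r}\Delta(B(y',r/2))^2
\]
whenever the supremum is small.

For $B=B(x,r)$ let $m_k$ be the supremum of $\Delta(B(y,2^{-k}r))$ over $d(x,y)\leq2C_1(1-2^{-k})r$. Then $m_k\to0$, because $q>4$. Let $\en(2C_1B)<\eps\leq2\eps_*$. If $\eps_*$ is small, then $m_{k+1}\leq2C_1\eps$ implies $m_k\leq2C_1\eps$. Downward induction bounds $m_0=\Delta(B)$. Applying this to a larger ball, and using Lemma~\ref{lem:gehring} again, we obtain the curvature bound.
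\end{proof}

\begin{cor}\label{cor:weak}
If $\|F_{A_n}\|_p$ is bounded then, after gauge transformations, a subsequence of $A_n$ is bounded in $\cV^1$ and converges in $L^q$. If in this gauge $F_{A_n}^+$ converges in $L^p$, then the subsequence converges in $\cV^1$.
\end{cor}

\begin{proof}
The proposition gives frames $s_i$ of $\fg$ with bounded potentials on a fixed finite cover. Take Lipschitz cutoffs with $\sum\chi_i^2=1$. The maps $(\chi_is_i^{-1})_i$ embed $\fg$ in a trivial bundle, and the projections onto the images are bounded in $\cV^0$. A subsequence of the projections converges uniformly. Polar decomposition then identifies the images with a fixed one by maps bounded in $\cV^0$. In the resulting gauges $A_n$ is bounded in $L^q$, hence in $\cV^1$.

Pass to a subsequence with weak limit $A$, and let $u_n=\Pi K(A_n-A)$. Then $u_n\to0$ uniformly and $A_n-A-d_Au_n\to0$ in $L^q$. Applying the gauge transformations generated by $u_n$ gives convergence in $L^q$. The last assertion follows from Lemma~\ref{lem:Q}.
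\end{proof}

The next lemma is the step which fails in Example~\ref{ex:cone}. Its constants are not scale invariant.

\begin{lem}\label{lem:shell}
For every $r$ there are $r^\flat\in(0,r/2)$ and $\eta^\flat>0$ with the following property. If $A$ is anti-self-dual on $B(x,r)\setminus B(x,r^\flat)$ and $\int|F_A|^2\leq\eta^\flat$ there, then $\int_{B(x,r)}\Omega(A)$ is within $\eps_*^2/10$ of an integer.
\end{lem}

\begin{proof}
By compactness there are $r^\flat$ and finitely many open embeddings $h:\R^4\to X$ such that, for every $x$, one of them satisfies $B(x,2r^\flat)\subset h(\{|z|<1\})$ and $h(\R^4)\subset B(x,r/2)$. Put $Y=h(\{3<|z|<4\})$ and $Y'=h(\{2<|z|<5\})$. The set $Y'$ is simply connected. Apply Proposition~\ref{prop:reg} and Lemma~\ref{lem:patch} at a sufficiently small fixed scale. They give a frame on $Y$ whose potential tends to zero in $L^q$ as $\eta^\flat\to0$. Now use \eqref{eq:transgression} with a cutoff which passes from $1$ to $0$ inside $Y$.
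\end{proof}

\section{Almost flat connections on annuli}\label{sec:model}

We compare almost flat connections with connections built from finitely many holonomies. For interpolation of lattice gauge fields in Euclidean space, compare \cite{Lu}.

Fix a center $x_0$ and a dyadic radius $r$. In this section and the next we rescale so that $r=1$, and write $|x|=d(x,x_0)$. Constants will not depend on $x_0$ or $r$. For a section, $O(\beta)$ means that the supremum norm and the $L^q$ norm of the covariant derivative are at most $C\beta$. For a $1$-form it refers to the $L^q$ norm.

\subsection{Model connections}
We use one nerve $\Sigma_j$, with $r_j/r$ a small fixed number. Let $\ell=Cr_j/r$ bound the rescaled diameters of the $\cU_v$, and put $B_v=B(x_v,3\ell)$. By linear local contractibility and doubling there is an integer $m\geq1$, independent of $j$, such that $w$ is within $m$ edges of $v$ whenever $\cU_w$ meets $\Lambda^3B_v$. Put $B_v^*=B(x_v,(3\Lambda^3+10m)\ell)$. Fix $r_j/r$ so that $\Lambda^2B_v^*$ has radius less than $1/100$. Let
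\[
D=\{3<|x|<9\},\qquad D_0=\{5.9<|x|<6.1\},\qquad\zeta=\sum_{|x_v|\leq6}\varphi_v.
\]
The function $\zeta$ passes from $1$ to $0$ inside $D_0$. Let $V$ be the set of vertices with $\cU_v\cap D\neq\emptyset$, ordered in some way. Let $\Gamma$ be the full subcomplex on $V$, and write $E_v=E_{x_v}$.

A \emph{lattice connection} $U$ consists of unit maps $U_{vw}=U_{wv}^{-1}:E_w\to E_v$ for the edges of $\Gamma$; we put $U_{vv}=1$. Let $\Phi(U)$ be the list of all holonomies, minus the identity, around based edge loops of length at most $2m+1$. Put $\nu=|\Phi|$.

For $y\in\Gamma$ with barycentric coordinates $y_v$, consider the Hermitian endomorphism $(y_vy_wU_{vw}/\sum y_u^2)$ of $\bigoplus E_v$. If $\nu=0$ it is a projection of rank one. So for $\nu$ below some $\nu_0>0$ its top eigenline defines a quaternionic line bundle $E_U$, with an induced connection $W(U)$. We pull these back to $D$ by $\varphi_j$. The fiber at $x_v$ is $E_v$.

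For $w$ within $m$ edges of $v$ in $\Gamma$, define $U_{wv}$ along a fixed shortest path. Projecting $(y_wU_{wv})_w$ to $E_U$ and normalizing, we obtain a frame $e_v$ of $E_U$. It is defined on $D\cap\{\varphi_v>0\}$, and on all of $\Lambda^3B_v$ if $3.5\leq|x_v|\leq8.5$. It satisfies $e_v(x_w)=U_{wv}$. If we identify each $E_w$ with $E_v$ by $U_{wv}$, the construction involves only the components $\Phi_v$ of $\Phi$ based at $v$. Consequently:
\begin{equation}\label{eq:model}
\parbox{0.86\textwidth}{On each simplex, $e_v^{-1}\nabla e_v$ depends smoothly on $y$ and $\Phi_v$ and vanishes when $\Phi_v=0$. The same holds for $e_v^{-1}e_wU_{wv}-1$ on simplices containing $v$ and $w$.}
\end{equation}

\begin{lem}\label{lem:compare}
Let $v\in V$, let $\beta$ be small, and let $A'$ be a connection on $B_v^*$ which has a frame with $\nabla s=O(\beta)$. Suppose that for each $w\in V$ within $m+1$ edges of $v$ there is a frame $s_w$ on $\Lambda B_w$, based at $x_w$, with $\nabla s_w=O(\beta)$ and $U_{ww'}=s_w(x_{w'})^{-1}$ for all edges with $w<w'$. Then $|\Phi_v(U)|\leq C\beta$. If moreover $\nu(U)<\nu_0$ and a unit map $g:E_U\to E$ satisfies
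\[
\sgn\sum\varphi_ws_we_w^{-1}g^{-1}=1+O(\beta)\quad\text{on }D\cap\{\varphi_v>0\},
\]
then $A'-g_*W(U)=O(\beta)$ on this set.
\end{lem}

\begin{proof}
We may take $s$ based at $x_v$. By Lemma~\ref{lem:P}, $s_w=(1+O(\beta))\,s\,s(x_w)^{-1}$ on $B_w$. So $U_{ww'}$ is within $C\beta$ of $s(x_w)s(x_{w'})^{-1}$, which gives the first claim. By \eqref{eq:model}, $\sum\varphi_ws_we_w^{-1}=(1+O(\beta))se_v^{-1}$. Hence $ge_v=(1+O(\beta))s$, and both connections have potential $O(\beta)$ in the frame $ge_v$.
\end{proof}

\subsection{Chern-Simons values}
The bundle $E_U$ is given by a map from $\Gamma$ to a quaternionic projective space. This space is $3$-connected, so the map extends piecewise smoothly over $\Sigma_j$. Since $\varphi_{j\#}T=z_j$, the number $\cs(\zeta,W(U))\in\R/\Z$ is the integral over $z_j$ of $\zeta$ times the pull-back of the universal Chern-Weil form. As a function of $U$ it is thus determined by the part of $\Sigma_j$ and $z_j$ over $\{|x|\leq10\}$, together with $V$ and the values of $\zeta$ at the vertices. By Proposition~\ref{prop:current}, \emph{only finitely many such functions occur}.

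Each of them is gauge invariant and real analytic, and by \eqref{eq:transgression} its differential vanishes on the compact algebraic set $\{\nu=0\}$. So it is constant on each of the finitely many components of this set. Let $\fS\subset\R$ be the $\Z$-periodic discrete set of all values so obtained, for all centers and radii. After decreasing $\nu_0$, we have
\begin{equation}\label{eq:cs}
\cs(\zeta,g_*W(U))\in\fS+\mathsf c(U)
\end{equation}
for every $g$, where $\mathsf c$ is a gauge invariant analytic function vanishing on $\{\nu=0\}$.

\begin{cor}\label{cor:neck}
For every $\delta>0$ there is $\mathsf L(\delta)>1$ with the following property. Put $\cC(s)=\int_{B(x,s)}\Omega(A)$. If $A$ is anti-self-dual with energy at most $1$ on $B(x,\mathsf L(\delta)s)\setminus B(x,s)$, then there is $\alpha\in\fS$ with $\cC(s)\leq\alpha+\delta$ and $\cC(\mathsf L(\delta)s)\geq\alpha-\delta$.
\end{cor}

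\begin{proof}
If $\mathsf L(\delta)$ is large, the region contains an annulus $\{2r<d(x,\cdot)<10r\}$ with $r$ dyadic and energy as small as we like. Proposition~\ref{prop:reg} gives frames $s_v$ there. Apply Lemma~\ref{lem:compare} with $U_{vw}=s_v(x_w)^{-1}$ for $v<w$ and $g=\sgn\sum\varphi_vs_ve_v^{-1}$. By \eqref{eq:transgression} and \eqref{eq:cs}, $\cs(\zeta,A)$ is within $\delta$ of $\fS$. Finally, $\Omega(A)\geq0$ in the region.
\end{proof}

\subsection{Scaling toward the flat connections}
The set $\{\nu=0\}$ may be singular. The next lemma, of \L ojasiewicz type, replaces multiplication by a scalar. Put $\mu=(\nu^4+\mathsf c^2)^{1/4}$.

\begin{lem}\label{lem:scale}
For every $\eps>0$ there is $\eps_0\in(0,\eps)$ with the following property. For all $\tau_0,\eta\in(0,1)$ there is a smooth family of gauge equivariant self-maps $U\mapsto U_\tau$ of $\{\nu<\nu_0\}$, for $\tau\in[\tau_0,1]$, such that $U_1=U$, $|U_\tau-U|\leq\eps$, and
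\[
|\tau^{-1}\Phi(U_\tau)-\Phi(U)|\leq\eps\mu(U)+\eta,\qquad|\tau^{-2}\mathsf c(U_\tau)-\mathsf c(U)|\leq\eps\mu(U)^2+\eta^2
\]
whenever $\mu(U)\leq\eps_0$.
\end{lem}

\begin{proof}
It suffices to treat one of the finitely many combinatorial types. The map $\Psi=(U,\Phi/\mu,\mathsf c/\mu^2)$ is smooth, bounded and globally subanalytic on $\{0<\mu\leq\nu_0/2\}$. Let $k(U)$ be the smaller of $1/\mu$ and $\inf\{|d\Psi(Z)|:d\mu(Z)=1\}$. By definable choice there is a subanalytic curve with $\mu(U(t))=t$ along which $k$ is at least half its supremum on $\{\mu=t\}$. Bounded subanalytic curves have convergent Puiseux expansions; see \cite{DM} for both facts. So the derivative of $\Psi(U(t))$ is $O(t^{\vartheta-1})$ for some $\vartheta>0$, and $k\leq C\mu^{\vartheta-1}<1/\mu$ for small $\mu$.

A partition of unity and averaging over the gauge group now give a smooth invariant vector field $Z$, defined for small $\mu>0$, with $d\mu(Z)=1$ and $|d\Psi(Z)|\leq C\mu^{\vartheta-1}$. Choose $\eps_0$ so that $\Psi$ varies by at most $\eps$ along its trajectories in $\{\mu\leq2\eps_0\}$. Let $\chi\geq0$ be smooth, compactly supported in $(0,2\eps_0)$, and equal to $1$ on $[\tau_0\eta/2,\eps_0]$; we may assume $\eta<\eps_0$. Define $U_\tau$ by following $-\chi(\mu)\mu Z$ for time $\log(1/\tau)$. If $\eta/2\leq\mu(U)\leq\eps_0$, then $\mu(U_\tau)=\tau\mu(U)$ and the estimates follow from the bound on the variation of $\Psi$. If $\mu(U)<\eta/2$, then $\mu(U_\tau)\leq\tau\eta/2$ and they are immediate.
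\end{proof}

\section{A modified anti-self-duality equation}\label{sec:damping}

We keep the annulus of Section~\ref{sec:model}. We choose positive constants in the order
\begin{equation}\label{eq:order}
\eps_*\gg\varrho\gg\eps_1\gg\eps,\qquad\eps_0\text{ as in Lemma~\ref{lem:scale}},\qquad\delta\ll\eps_0^2,\qquad\eta=\sqrt{\varrho\delta}.
\end{equation}
The damping factor $\tau_0\in(0,1)$ is \emph{arbitrary}. The constants $C$ below are independent of all these numbers.

Roughly speaking, we write a connection as $W(U)+a$ on the outer side of $D_0$ and as $W(U_\tau)+\tau a$ on the inner side, and ask both expressions to be nearly anti-self-dual. The lattice connection $U$, the identification of $E_U$ with $E$, and the factor $\tau$ are additional unknowns. They come with additional equations, which put $a$ in a good gauge and force $\tau=\tau_0$ when $a$ and $\mu(U)$ are small.

\subsection{Reference frames}
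Call a connection irreducible if its stabilizer is trivial. If $A_n$ and $g_nA_n$ converge, then a subsequence of $g_n$ converges uniformly, and hence in $\cV^0$. So the usual proof of the slice theorem \cite[Section 4.2]{DK} applies, with the slices $A+\cT$ of Proposition~\ref{prop:index}. The orbits of irreducible connections form a separable Banach manifold, which is metrized by means of the invariant distance $\|A-A'\|_q+\|F_A-F_{A'}\|_p$. It has $C^2$ partitions of unity, because $p,q>2$.

Let $Z=\{1/3<|x|<13\}$, and let $\mathcal O$ be the set of irreducible connections with $\|F_A\|_{L^p(Z)}<2\eps_1$. For $A\in\mathcal O$ and $v\in V$ there are frames $s_v=s_v(A)$ on $B_v^*$, based at $x_v$, equivariant and $C^2$ in $A$, with
\begin{equation}\label{eq:reference}
\|\nabla s_v\|_q\leq C\en(\Lambda^2B_v^*)+\tau_0\eta.
\end{equation}
Indeed, for one connection Proposition~\ref{prop:reg} gives a frame on $\Lambda B_v^*$ which satisfies such an inequality strictly. The same frame works nearby in a slice, and we transport it by the gauge group. Any two such choices are uniformly $C\eps_1$-close on $B_v^*$ by Lemma~\ref{lem:P}. So we may average by a partition of unity on the orbit space and apply $\sgn$.

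The derivative of $s_v$ along a slice is a compact operator into $\cV^0$. To see this, note that if $u$ is the derivative of the gauge transformation relating two slices, then $d_Au$ is a difference of slice vectors, and slices embed compactly in $L^q$.

\subsection{The equations}
Let $\theta$ be a gauge invariant $C^2$ function of $A$, with values in $[0,1]$ and closed support contained in $\mathcal O$. It will be specified in Section~\ref{sec:proof}. The additional unknown is $y=(\gamma,\xi,t)$. Here $\gamma\in\cV^0(\fg)$ vanishes at $x_v$ for all $v\in V$, the vector $\xi$ has a component $\xi_{vw}\in\fg_{x_w}$ for each edge with $v<w$, and $t\in\R$. We require $\sup|\gamma|<\varrho$ and $|\xi|<\varrho$.

Let $\kappa\in[0,1]$ and $\tau\in[\tau_0,1]$ be smooth functions of $\theta t$ such that
\[
\kappa=0\ \text{ if }\theta t\leq0,\qquad\kappa=1\ \text{ if }\theta t\geq1,\qquad\tau=1\ \text{ if }\theta t\leq1,\qquad\tau=\tau_0\ \text{ if }\theta t\geq2.
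\]
Put $\tau_v=\tau$ if $|x_v|\leq6$ and $\tau_v=1$ otherwise, and let $\psi=\sum\varphi_v\tau_v=1-\zeta+\tau\zeta$.

For $A\in\mathcal O$ define $U$ by $\xi_{vw}=-\im(s_v(x_w)U_{vw})$, with the real part positive. Then $\nu(U)\leq C\varrho<\nu_0$. Identify $E_{U_\tau}$ with $E_U$ by normalized orthogonal projection. Write $W=W(U)$ and $W'=W(U_\tau)$, and let $\bar e_v$ be the frame $e_v$ belonging to $U_{\tau_v}$. Then $W'-W$ and $e_v^{-1}\bar e_v-1$ are $O(\eps)$. Define a unit map $g:E_U\to E$ over $D$ by
\[
\gamma=-\im\sum\varphi_vs_v\bar e_v^{-1}g^{-1},
\]
again with the real part positive. This is possible because the maps $s_v\bar e_v^{-1}$ in the sum are $C\varrho$-close to each other. Now put
\[
a=\psi^{-1}\big(A-g_*((1-\zeta)W+\zeta W')\big),\qquad A^o=g_*W+a,\qquad A^i=g_*W'+\tau a,
\]
and $b=A^i-A^o$. Then $A=(1-\zeta)A^o+\zeta A^i$. We extend $A^o$ outward and $A^i$ inward by $A$. Their curvatures satisfy
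\begin{equation}\label{eq:curv}
F_A^+=(1-\zeta)F^{o+}+\zeta F^{i+}+\fp,\qquad\fp=\big(d\zeta\wedge b-\zeta(1-\zeta)\,b\wedge b\big)^+.
\end{equation}
The form $\fp$ is supported in $D_0$ and vanishes if $\tau=1$. It will be the right-hand side of the modified equation.

To state the equations for $y$, put $f_v=ge_v$ and
\[
u_v^0=-\tau_v^{-1}\im(s_v\bar e_v^{-1}g^{-1}).
\]
At an adjacent vertex this equals $-\tau_v^{-1}\im(s_v(x_w)(U_{\tau_v})_{vw})$, which we take as the definition of $u_v^0(x_w)$ in all cases. Call $v$ \emph{central} if $5\leq|x_v|\leq7$. Let $\omega_v$ be the potential of $A^o$ in the frame $f_v$. For central $v$ put
\[
u_v^1=f_v\,(P_{\Lambda B_v}\omega_v)\,f_v^{-1},\qquad u_v=(1-\kappa)u_v^0+\kappa u_v^1,
\]
and for all other $v$ put $u_v=u_v^0$. Fix a smooth $h:\R\to[0,1]$ which equals $1$ on $(-\infty,\frac12]$ and $0$ on $[1,\infty)$. The \emph{auxiliary equations} are
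\begin{align}
\gamma+\sum_{v\text{ central}}\varphi_v(\psi u_v-\tau_vu_v^0)&=0,\label{eq:aux1}\\
u_v(x_w)&=0\quad\text{for all edges with }v<w,\label{eq:aux2}\\
t-2\theta\,h(\mu(U)/\eps_0)\,h(\|a\|_{L^q(D)}/\eps_0)&=0.\label{eq:aux3}
\end{align}
Their left sides lie in the same Banach spaces as $\gamma$, $\xi$ and $t$. Since $\gamma=\sum\varphi_v\tau_vu_v^0$ on $D$, equation \eqref{eq:aux1} says there that
\begin{equation}\label{eq:sumzero}
\sum\varphi_vu_v=0.
\end{equation}
Where $\theta=0$ we have $\fp=0$, and the left sides are exactly $\gamma,\xi,t$. We use these expressions for $A\notin\mathcal O$. All maps are then $C^2$ and gauge equivariant.

\begin{lem}\label{lem:confine}
If $A\in\mathcal O$ and the auxiliary equations hold, then
\[
\nu(U)+\|a\|_q+\sup|\gamma|+|\xi|\leq C\eps_1,\qquad\|\fp\|_p\leq C\eps.
\]
\end{lem}

\begin{proof}
If $\theta t=0$, then $\gamma=\xi=0$ and $\tau=1$, and Lemma~\ref{lem:compare} applies. Otherwise $\mu(U)$ and $\|a\|_q$ are at most $\eps_0$, by \eqref{eq:aux3}. So $b=O(\eps)$, which bounds $\fp$. For central $v$, the frames $s_v$ and $g\bar e_v$ are both based at $x_v$ and have $A$-derivative $O(\eps_1)$. By Lemma~\ref{lem:P} they are $C\eps_1$-close on $\Lambda B_v$. Thus $|\tau_vu_v^0|$, $|u_v^1|$ and $|\xi_{vw}|$ are at most $C\eps_1$. As $\kappa<1$ only when $\tau=1$, equation \eqref{eq:aux1} bounds $\gamma$. For the other $v$, equation \eqref{eq:aux2} says that $(U_{\tau_v})_{vw}=s_v(x_w)^{-1}$, so $|\xi_{vw}|\leq C\eps$.
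\end{proof}

\subsection{The damping estimate}
Let $\chi_-$ be a cutoff equal to $1$ for $|x|\leq\frac12$ and to $0$ for $|x|\geq1$. Let $\chi_+$ be a cutoff equal to $1$ for $|x|\leq11$ and to $0$ for $|x|\geq12$.

\begin{prop}\label{prop:damping}
Suppose that $\theta(A)=1$, that the auxiliary equations hold, and that $F_A^+=\fp$ on $Z$. If for some $\alpha\in\fS$
\[
\cs(\chi_+,A)\leq\alpha+\delta\qquad\text{and}\qquad\cs(\chi_-,A)\geq\alpha-\tau_0^2\delta,
\]
then $\cs(\chi_-,A)\leq\alpha+\tau_0^2$.
\end{prop}

\begin{proof}
Put $N=\mu(U)+\|a\|_{L^q(D)}$. By Lemma~\ref{lem:confine} and the choice of $\eps_1$ we have $N\leq\varrho$. If $\tau<1$ then $\mu(U)\leq\eps_0$, so Lemma~\ref{lem:scale} applies. We will show that $N^2\leq C\delta$. We suppress $g$ when writing curvatures.

\emph{Step 1: curvature.} On $D$,
\[
\tau^{-1}F^i-F^o=\tau^{-1}F_{W'}-F_W+[W'-W,a]+(\tau-1)\,a\wedge a.
\]
Taylor's formula in \eqref{eq:model} and Lemma~\ref{lem:scale} give $|\tau^{-1}F_{W'}-F_W|\leq C(\varrho N+\eta)$. By \eqref{eq:curv} and the hypothesis, $\psi F^{o+}=-\tau\zeta(\tau^{-1}F^i-F^o)^+$, and $\tau\zeta\leq\psi$. Hence
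\begin{equation}\label{eq:step1}
\|\tau^{-1}F^i-F^o\|_{L^p(D)}+\|F^{o+}\|_{L^p(D)}+\tau^{-1}\|F^{i+}\|_{L^p(D)}\leq C(\varrho N+\eta).
\end{equation}

\emph{Step 2: energy.} The numbers $\cs(\chi_\pm,A)$, $\cs(\zeta,g_*W)$ and $\cs(\zeta,g_*W')$ differ from each other by at most $C\eps_1$. Since $\fS$ is discrete and periodic, \eqref{eq:cs} shows that the last two equal $\alpha+\mathsf c(U)$ and $\alpha+\mathsf c(U_\tau)$. Put $J^o=\cs(\zeta,A^o)-\alpha$ and $J^i=\tau^{-2}(\cs(\zeta,A^i)-\alpha)$. By \eqref{eq:transgression},
\begin{align}
J^o&=\mathsf c(U)+\int d\zeta\wedge\langle a\wedge(F_W+F^o-\tfrac13a\wedge a)\rangle,\label{eq:Jo}\\
J^i&=\tau^{-2}\mathsf c(U_\tau)+\int d\zeta\wedge\langle a\wedge(\tau^{-1}F_{W'}+\tau^{-1}F^i-\tfrac\tau3a\wedge a)\rangle.\notag
\end{align}
As $N\eta\leq\varrho N^2+\delta$, we obtain $|J^i-J^o|\leq C(\varrho N^2+\delta)$. Let
\[
\cE_o=\int(\chi_+-\zeta)|F^o|^2,\qquad\cE_i=\tau^{-2}\int(\zeta-\chi_-)|F^i|^2.
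\]
The two hypotheses on $\cs$ and \eqref{eq:step1} give
\[
J^o+\cE_o\leq\delta+C(\varrho N+\eta)^2,\qquad J^i-\cE_i\geq-\delta-C(\varrho N+\eta)^2.
\]
With $\beta^2=\varrho N^2+\delta$, it follows that
\begin{equation}\label{eq:step2}
\cE_o+\cE_i+|J^o|+|J^i|\leq C\beta^2.
\end{equation}
Using \eqref{eq:step1} again, we see that $F^o$ on $\{3<|x|<11\}$ and $\tau^{-1}F^i$ on $\{1<|x|<9\}$ have $L^2$ norm at most $C\beta$. Note that $\beta$ is small and $N^2+\varrho N+\eta\leq C\beta$.

\emph{Step 3: we claim that $\nu(U)+\|a\|_{L^q(D)}\leq C\beta$.} If $u_v^0$ occurs in $u_v$, then $v$ is not central or $\tau=1$. In both cases $A$ is anti-self-dual near $x_v$ and equals $A^o$ or $A^i$ there. So \eqref{eq:reference} gives $\nabla s_v=O(\tau_v\beta)$.

First let $|x_v|<4$ or $|x_v|>8$. Near $x_v$ we have $\gamma=0$, and the edges of $U_{\tau_v}$ are given by the frames $s_w$. Lemma~\ref{lem:compare}, applied to $A$ and $U_{\tau_v}$, gives $|\Phi_v(U_{\tau_v})|\leq C\tau_v\beta$, and $\tau_va=O(\tau_v\beta)$ on $D\cap\{\varphi_v>0\}$. By Lemma~\ref{lem:scale}, $|\Phi_v(U)|\leq C\beta$.

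Next let $3.5\leq|x_v|\leq8.5$. We show that $\tilde u_v=f_v^{-1}u_vf_v$ satisfies
\begin{equation}\label{eq:goodframe}
\tilde u_v=O(N+\beta),\qquad d\tilde u_v=\omega_v+O(\beta)\qquad\text{on }\Lambda B_v.
\end{equation}
It suffices to check this for $u_v^1$ and for $u_v^0$ whenever they occur. We have $\omega_v=O(N)$ and $d\omega_v=F^o-\omega_v\wedge\omega_v$. So Lemma~\ref{lem:gehring} gives $\|d\omega_v\|_{L^p(\Lambda^2B_v)}\leq C\beta$, and Lemma~\ref{lem:P} settles the case of $u_v^1$.

For $u_v^0$, let $\bar\omega$ be the potential of $A$ in the frame $g\bar e_v$. By \eqref{eq:model} and Lemma~\ref{lem:scale}, $\tau_v^{-1}\bar\omega=\omega_v+O(\beta)$. The function $k=(g\bar e_v)^{-1}s_v$ satisfies $k(x_v)=1$ and $dk=ks_v^{-1}\nabla s_v-\bar\omega k$. Hence $k=1+O(\tau_v(N+\beta))$ by Lemma~\ref{lem:P}, and $-\tau_v^{-1}d\im k=\omega_v+O(\beta)$. Finally, $f_v^{-1}u_v^0f_v$ is the conjugate of $-\tau_v^{-1}\im k$ by $e_v^{-1}\bar e_v=1+O(\eps)$. This proves \eqref{eq:goodframe}.

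By \eqref{eq:goodframe}, the frames $\hat s_v=\exp(-u_v)f_v$ have $A^o$-derivative $O(\beta)$. They are based at $x_v$, and $\hat s_v(x_w)=U_{wv}$ for edges with $v<w$, by \eqref{eq:aux2}. By \eqref{eq:sumzero},
\[
\sum\varphi_v\hat s_ve_v^{-1}g^{-1}=\sum\varphi_v\exp(-u_v)=1+O((N+\beta)^2)=1+O(\beta).
\]
Proposition~\ref{prop:reg} gives frames on the balls $B_v^*$ with $A^o$-derivative $O(\beta)$. So Lemma~\ref{lem:compare} applies to $A^o$ and $U$ at all vertices with $4\leq|x_v|\leq8$. This proves the claim.

\emph{Step 4.} By \eqref{eq:Jo}, \eqref{eq:step2} and Step 3, $|\mathsf c(U)|\leq C\beta^2$. Thus $N^2\leq C(\varrho N^2+\delta)$. By the choice of $\varrho$ and $\delta$, we get $N^2\leq C\delta<\eps_0^2/4$. Now \eqref{eq:aux3} gives $t=2$, so $\tau=\tau_0$. Finally
\[
\cs(\chi_-,A)-\alpha\leq\tau^2\big(J^i+C(\varrho N+\eta)^2\big)\leq C\delta\tau_0^2\leq\tau_0^2.\qedhere
\]
\end{proof}

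\subsection{The Fredholm property}
Suppose now that finitely many annuli are given, each with its own $\theta$, $\tau_0$ and unknown $y$. We consider the system
\begin{equation}\label{eq:system}
F_A^+=\sum\fp,\quad\text{together with all auxiliary equations.}
\end{equation}

\begin{lem}\label{lem:fredholm}
At a solution with $A$ irreducible, the linearization of \eqref{eq:system} on a slice is Fredholm of index $1$. A sequence of solutions with $\|F_A\|_p$ bounded has a subsequence which converges, up to gauge, to a solution.
\end{lem}

\begin{proof}
We ignore the finitely many variables $\xi,t$ and their equally many equations. Vary $A$ in $\cT$. The variations of $s_v$ and $g$ are compact in $\cV^0$, and those of $a$, $b$ and $\omega_v$ are compact in $L^q$. By Lemma~\ref{lem:P}, the variation of $u_v^1$ is compact in $\cV^0$. So the variations of $\fp$ and of \eqref{eq:aux1} are compact, and the linearization is triangular modulo compact operators. Its first diagonal entry is $d_A^+|_\cT$, which has index $1$ by \eqref{eq:indexone}.

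Now vary $\gamma$, and write the variation of $g$ as $\vartheta g$. The variations of $\gamma$ and of $\tau_vu_v^0$ are obtained from $\vartheta$ by multiplication with matrix functions of class $\cV^0$ which are uniformly $C\varrho$-close to the identity. The variation of $\omega_v$ is $d(\psi^{-1}f_v^{-1}\vartheta f_v)$ plus a term which is bounded in $\cV^1$ and compact in $L^q$. By Lemma~\ref{lem:P}, the variation of $\psi u_v^1$ is therefore $\vartheta+\psi[\vartheta,u_v^1]$ plus a compact term. Thus the derivative of \eqref{eq:aux1} in $\gamma$ is an invertible multiplication operator plus a compact operator. This proves the first assertion.

For the second, use the gauge of Corollary~\ref{cor:weak} and consider one annulus. We may assume that $\theta t\neq0$ along the sequence, since otherwise $\gamma,\xi,\fp$ vanish. Then $g$ is bounded in $\cV^0$ on $D$. We may assume that it converges locally uniformly and that all finite-dimensional parameters converge. For central $v$ the forms $\omega_v$ are bounded in $\cV^1$. By Lemma~\ref{lem:P}, the $u_v^1$ are precompact in $C^0$, and
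\begin{equation}\label{eq:precompact}
\nabla^W(g^{-1}u_v^1g)-g^{-1}ag\quad\text{is precompact in }L^q.
\end{equation}
If $\fp\neq0$ then $\kappa=1$, so $\sum\varphi_vg^{-1}u_v^1g=0$ on $D_0$. Differentiating this identity shows that $a$ is precompact in $L^q(D_0)$. Hence $\fp$ is precompact in $L^p$. As this holds for every annulus, a subsequence of the connections converges in $\cV^1$.

The limit lies in the support of $\theta$, so the frames $s_v$ converge too. Differentiate $\psi\sum\varphi_vu_v=0$, and use \eqref{eq:precompact}. We find that $\psi a$, multiplied by uniformly convergent matrix functions $C\varrho$-close to the identity, is locally precompact in $L^q(D)$. But $\psi a=(\nabla g)g^{-1}$, for the connection induced by $A$ and $(1-\zeta)W+\zeta W'$. So a subsequence of the $g$ converges locally in $\cV^0$. By \eqref{eq:aux1}, the sections $\gamma$ are supported in a fixed compact subset of $D$, so they converge as well. By Lemma~\ref{lem:confine} the limit satisfies $\sup|\gamma|<\varrho$ and $|\xi|<\varrho$.
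\end{proof}

\section{Proof of the main results}\label{sec:proof}

\subsection{Choice of the annuli}
Fix $\varrho$ and $\eps_1$ as in \eqref{eq:order}. Choose $\eps_2\ll\eps_1$ such that $\eps_2^2<\eps_*^2/8$ and distinct points of $\fS$ are more than $3\eps_2^2$ apart. Fix an integer $n>\eps_2^{-2}$. Then choose $\eps\ll\eps_2\eps_*^3/n$, followed by $\eps_0$, $\delta$ and $\eta$.

We choose $5n$ decreasing dyadic radii, in $n$ groups of five. For each radius $r$, let $r^\flat$ and $\eta^\flat$ be given by Lemma~\ref{lem:shell} applied to $r/4$. Choose $\tau_0=\tau_0(r)$ with $2\tau_0^2\leq\eta^\flat$, and put
\[
r^+=20\,\mathsf L(\delta)\,r,\qquad r^-=r^\flat/\mathsf L(\tau_0^2\delta).
\]
For the first radius we require $r^+$ to be small. If $r'$ follows $r$, we require $(r')^+<r^-/100$.

By the decomposition theorem of dimension theory \cite{HW}, $X$ is a union of five zero-dimensional sets. Each of them can be covered by pairwise disjoint open sets of arbitrarily small diameter. So, once the five radii of the $k$-th group are chosen, we can assign to each such radius $r$ a finite family of pairwise disjoint nonempty open sets of diameter at most $r/8$, in such a way that the five families cover $X$. Choose $d_k>0$, less than $r^-/2$ for all five radii, such that every ball of radius $d_k$ lies in one of these sets. Let $D_k=2r^+$ for the first radius of the group. We start the next group so that $D_{k+1}<d_k$.

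To each set $Y$ in the family of a radius $r$ we attach the annulus with radius $r$, a center in $Y$, damping factor $\tau_0(r)$, and
\[
\theta(A)=h\Big(\frac{\|F_A\|_{L^p(Z)}}{\eps_1}\Big)\Big(1-h\Big(\frac{4}{\eps_*^2}\int_Y|F_A|^2\Big)\Big)\,h\Big(\frac{\|F_A\|_2^2}2\Big)\,h\Big(R\,\frac{1+\|F_A^+\|_p^p}{\|F_A\|_p^p}\Big).
\]
The first norm is rescaled as in Section~\ref{sec:damping}, and the last two factors use norms on $X$.

The constant $R$ is chosen as follows. The axis of a nontrivial parallel gauge transformation is a parallel line bundle, which is trivial because $H^1(X;\Z/2)=0$. So a reducible connection has a parallel unit section, and its curvature is a closed scalar form times this section. By Lemma~\ref{lem:gehring} and \eqref{eq:energy}, it satisfies $\|F_A\|_p^p\leq C(1+\|F_A^+\|_p^p)$. We take $R=2C$. Then $\theta$ vanishes near every reducible connection, and its support lies in $\mathcal O$.

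Let $\mathcal M$ be the space of solutions of \eqref{eq:system} modulo gauge transformations.

\begin{prop}\label{prop:compact}
The space $\mathcal M$ is compact.
\end{prop}

\begin{proof}
For any $A$, the second and third factors of $\theta$ show that at most $16/\eps_*^2$ annuli of each radius have $\theta\neq0$. By Lemma~\ref{lem:confine}, the choice of $\eps$, and \eqref{eq:energy}, every solution satisfies
\begin{equation}\label{eq:total}
\|F_A^+\|_2^2\leq\eps_*^2/100,\qquad\|F_A\|_2^2\leq0.52.
\end{equation}
Also $\|F_A^+\|_p$ is bounded on $\mathcal M$, since there are finitely many annuli. By Lemma~\ref{lem:fredholm} it suffices to bound $\|F_A\|_p$.

Suppose that a solution has $\|F_A\|_p$ very large. Then the last two factors of every $\theta$ equal $1$. Moreover there is a point $x$ with
\begin{equation}\label{eq:concentrate}
\int_{B(x,d_n)}|F_A|^2\geq\eps_*^2/4,
\end{equation}
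since otherwise Proposition~\ref{prop:reg} would apply to all balls of some fixed radius. The $n$ sets $B(x,D_k)\setminus B(x,d_k)$ are disjoint, so one of them, which we call $N$, has energy at most $\eps_2^2$. Choose a set $Y\supset B(x,d_k)$ of this group, and let $r$ be its radius. Put $N'=B(x,r^+)\setminus B(x,r^-)\subset N$.

No other annulus contributes to $\sum\fp$ on $N'$. Indeed, let $(Y',r')$ be another pair whose set $D_0$ meets $N'$. If $r'<r$, then $Y'\subset N$ by the separation of the radii. If $r'=r$, then $Y'$ is disjoint from $B(x,d_k)$, and again $Y'\subset N$. In both cases the second factor of its function $\theta$ vanishes. If $r'>r$, then its set $Z$ contains $B(x,d_n)$, and the first factor vanishes by \eqref{eq:concentrate}, because $\eps_1\ll\eps_*$.

Thus $F_A^+=\fp$ on $N'$, where $\fp$ belongs to $Y$. The set $N'$ contains the $r/12$-neighborhood of the corresponding set $Z$. So Proposition~\ref{prop:reg} gives $\|F_A\|_{L^p(Z)}\leq C(\eps_2+\eps)\leq\eps_1/2$. Together with \eqref{eq:concentrate}, this shows that $\theta(A)=1$ for $Y$.

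Put $\cC(s)=\int_{B(x,s)}\Omega(A)$. Apply Corollary~\ref{cor:neck} between the radii $20r$ and $r^+$, and between $r^-$ and $r^\flat$. The function $\cC$ varies by at most $\eps_2^2$ on $[r^-,r^+]$. So the two resulting elements of $\fS$ differ by at most $\eps_2^2+2\delta$, and hence are equal to the same $\alpha$. Since $\Omega(A)\geq0$ on $N'\setminus D_0$,
\[
\cs(\chi_+,A)\leq\cC(20r)\leq\alpha+\delta,\qquad\cs(\chi_-,A)\geq\cC(r/4)\geq\cC(r^\flat)\geq\alpha-\tau_0^2\delta.
\]
Proposition~\ref{prop:damping} now gives $\cC(r/4)\leq\alpha+\tau_0^2$. Therefore the energy of $A$ on $B(x,r/4)\setminus B(x,r^\flat)$, where $A$ is anti-self-dual, is at most $2\tau_0^2\leq\eta^\flat$. By Lemma~\ref{lem:shell}, $\cC(r/4)$ is within $\eps_*^2/10$ of an integer. But \eqref{eq:total} and \eqref{eq:concentrate} give $\eps_*^2/5\leq\cC(r/4)\leq0.52$. This is a contradiction.
\end{proof}

\subsection{Conclusion of the proof}
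The remaining argument is that of \cite{FS}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $X$ carries such a metric, and form $\mathcal M$ as above. Near a reducible connection, the system \eqref{eq:system} says that $F_A^+=0$ and that all $y$ vanish.

A reducible connection splits $\fg$ as $\R\oplus L'$. Comparing $w_2$ and $p_1$, we see that $\mathsf e'=c_1(L')$ is congruent to $\mathsf e$ modulo $2$ and has square $-2$. The integral classes $(\mathsf e\pm\mathsf e')/2$ have sum $\mathsf e$, and their squares add up to $-2$. By hypothesis one of them is zero. So $L'\cong L$, after changing the sign of the parallel section if necessary. By Lemma~\ref{lem:Q}, $L$ has exactly one anti-self-dual connection up to gauge. Hence $\mathcal M$ contains exactly one reducible point $A_0$. Its stabilizer is a circle, since $L$ is nontrivial.

Choose a slice $\cT_\R\oplus\cT_L$ at $A_0$, with $\cT_L$ a complex subspace. The linearized equation is an isomorphism on $\cT_\R$. On $\cT_L$ it is complex linear of real index $2$, by Proposition~\ref{prop:index}. We make it surjective by adding a complex linear map of finite rank, multiplied by an invariant cutoff. We take the cutoff supported in a small closed ball on which the equation is proper, so that compactness is preserved. The solutions in the slice near $A_0$ now form a disc on which the circle acts by rotation. So a neighborhood of $A_0$ in $\mathcal M$ is a half-open interval, and its other points are regular solutions.

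By Proposition~\ref{prop:compact} and Lemma~\ref{lem:fredholm}, there are finitely many $C^2$ sections, vanishing near $A_0$, which span the cokernels of the linearized system along $\mathcal M$. Add their linear combinations, with coefficients in $\R^k$, to the system. Near $\mathcal M\times\{0\}$ the parametrized solution space is a manifold of dimension $k+1$, of class $C^2$ in its interior, whose boundary is an open subset of $\{A_0\}\times\R^k$. Take a compact neighborhood of $\mathcal M\times\{0\}$ in it. By Sard's theorem the projection to $\R^k$ has arbitrarily small regular values. The fiber over a sufficiently small one avoids the frontier of the neighborhood. It is therefore a compact $1$-manifold with exactly one boundary point, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E8}]
With a suitable orientation the connected sum is simply connected and has intersection form $-kE_8$. This form is negative definite, has a vector of square $-2$, and has none of square $-1$. So Theorem~\ref{thm:main} applies.
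\end{proof}

\end{document}
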